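\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Summable correlations for two-dimensional $O(N)$ models\\ with long-range couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox{14cm}{\textbf{Abstract.} Let $(S_x)_{x\in\Z^2}$ be the classical $O(N)$ model with $N\ge3$ and couplings satisfying $|J_{xy}|\le\beta\|x-y\|^{-s}$. We show that for all $s\ge4$ and all $\beta<\infty$ the two-point function is $O(\|x-y\|^{-s})$ in every Gibbs measure. For ferromagnets the exponent is sharp, and the result fails both for $s<4$ and for $N=2$. Thus the absence of a low-temperature phase with slow decay, predicted by Polyakov and recently proved for nearest-neighbor couplings, holds for all power laws for which the associated random walk is recurrent. This includes the marginal exponent $s=4$, where the couplings have infinite second moment and where simulations have suggested a phase with logarithmic decay. We also show that the temperature at which the ferromagnetic susceptibility diverges tends to $0$ as $s\uparrow4$.}
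\end{center}

\tableofcontents

\section{Introduction and main results}

Consider spins $S_x$, $x\in\Z^2$, with values in the unit sphere of $\R^N$, and real couplings $J_{xy}=J_{yx}$, $x\ne y$, satisfying
\begin{equation}\label{eq:J}
|J_{xy}|\le\beta\|x-y\|^{-s}
\end{equation}
for some $\beta<\infty$ and $s>2$. Here $\|\cdot\|$ is the $\infty$-norm, and the inverse temperature is absorbed in $J$. For a finite set $\Lambda\subset\Z^2$, a \emph{boundary condition} is a family $\tau=(\tau_y)_{y\notin\Lambda}$ of vectors of Euclidean length $|\tau_y|\le1$. We write $\la\cdot\ra_\Lambda^{J,\tau}$ for the expectation under the probability measure whose density with respect to independent uniform spins in $\Lambda$ is proportional to $e^W$, where
\[
W=\sum_{\{u,v\}\cap\Lambda\ne\emptyset}J_{uv}\,S_u\cdot S_v,\qquad S_y=\tau_y\text{ for }y\notin\Lambda .
\]
The choice $\tau=0$ is the free boundary condition. A Gibbs measure is a law on configurations in all of $\Z^2$ whose conditional laws in finite sets are of this form. We write $B_r(x)=\{y\in\Z^2:\|y-x\|\le r\}$ and $B_r=B_r(0)$ for real $r\ge0$.

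The random walk with steps of weight $\|x\|^{-s}$ is recurrent exactly for $s\ge4$, and this threshold decides whether the rotation symmetry can be broken. For $s<4$ the ferromagnet with couplings $\beta|x-y|^{-s}$ is magnetized when $\beta$ is large \cite{KP,FILS}. For $s\ge4$ the Mermin--Wagner theorem applies \cite{Mermin,BPK,ISV}, so that $\la S_x\cdot S_y\ra$ tends to $0$ at large distances. The question is how fast it does so. For $s>4$, Messager, Miracle-Sol\'e and Ruiz \cite{MMR} extended the bound of McBryan and Spencer \cite{MS}, which is a power of the distance with an exponent that is small at low temperature. For $s=4$ they obtained a bound that is slower than a power. Gagnebin and Velenik \cite{GV} treated general interactions for $s>4$ and list the case $s=4$ among their open problems. For $N=2$ a small power is the best one can hope for, by the theorem of Fr\"ohlich and Spencer \cite{FS} and Ginibre's inequality \cite{Ginibre}.

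For $N\ge3$, Polyakov \cite{Polyakov} predicted that the short-range model behaves at every temperature as it does at high temperature. Exponential decay for the nearest-neighbor ferromagnet was proved in 2026 by OpenAI \cite{OpenAI} and by Ding, Huang and Yang \cite{DHY}; see \cite{Li} for a short proof and \cite{Oshikawa,Pei} for related models. To our knowledge, couplings with a power-law tail have not been covered, and for $s=4$ even the expected answer has been unclear. At this exponent $\sum_x\|x\|^2\|x\|^{-s}$ diverges, so the spin-wave stiffness is infinite. Monte Carlo simulations of the Heisenberg model with $s=4$, on systems of side length up to $8192$, have been interpreted as showing a low-temperature phase with logarithmic quasi-long-range order \cite{MC}. The following theorem shows that there is no such phase.

\begin{theorem}\label{theo:main}
Let $N\ge3$, $s\ge4$ and $\beta<\infty$. There exists a constant $C=C(N,s,\beta)$ such that the following holds for all couplings satisfying \eqref{eq:J}.
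\begin{itemize}
\item[(a)] For all $r\ge0$ and all boundary conditions $\tau$ one has $|\la S_0\ra_{B_r}^{J,\tau}|\le C(1+r)^{2-s}$.
\item[(b)] In every Gibbs measure, and in every finite volume with free boundary condition,
\[
|\la S_x\cdot S_y\ra|\le C\|x-y\|^{-s}\qquad\text{for all }x\ne y .
\]
\end{itemize}
\end{theorem}

In particular, the susceptibility $\sum_y|\la S_x\cdot S_y\ra|$ is finite at every temperature. The couplings may have arbitrary signs and need not be translation invariant. By the results quoted above, neither $N\ge3$ nor $s\ge4$ can be dropped. The theorem concerns the spin correlations only; we do not prove uniqueness of the Gibbs measure. Our constant $C$ is very large at low temperature, so the theorem says nothing about the sizes that can be simulated.

For ferromagnets the bound in (b) has the right order. For one-dimensional chains with $N\le4$ above the critical temperature, the corresponding statement is due to Spohn and Zwerger \cite{SZ}.

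\begin{corollary}\label{coro:sharp}
Let $N\ge3$, $s\ge4$, $\beta>0$ and $J_{xy}=\beta\|x-y\|^{-s}$. There exist $0<c<C<\infty$ such that for all finite $\Lambda$ and all distinct $x,y\in\Lambda$
\[
c\|x-y\|^{-s}\le\la S_x\cdot S_y\ra_\Lambda^{J,0}\le C\|x-y\|^{-s}.
\]
\end{corollary}

It is natural to ask what happens when $s$ approaches $4$ from below. The next theorem shows that the temperature below which the ferromagnetic susceptibility can be infinite tends to $0$.

\begin{theorem}\label{theo:below}
Let $N\ge3$ and $\beta<\infty$. There exist $\delta>0$ and $C<\infty$ such that for all couplings with $0\le J_{xy}\le\beta\|x-y\|^{-4+\delta}$, all finite $\Lambda$ and all $x\in\Lambda$,
\[
\sum_{y\in\Lambda}\la S_x\cdot S_y\ra_\Lambda^{J,0}\le C .
\]
\end{theorem}

The proof of Theorem \ref{theo:main} combines two mechanisms. The first is that the cost of a slowly varying rotation is the energy of an electric network in which the conductance of $\{u,v\}$ is an \emph{expected} bond energy. For a long edge this is much smaller than $|J_{uv}|$, and we show that these reduced conductances have a finite second moment even for $s=4$. The idea that marginal couplings are damped by the magnetization goes back to Thouless \cite{Thouless}; see also Aizenman and Newman \cite{AN}. The second mechanism is that a rotation about one axis can be produced from rotations about the two other axes, at any smaller scale. Exploiting this through a fourth-order identity, summed over many scales, is the central idea of \cite{OpenAI}. The estimates there use the size of the couplings themselves, which loses logarithmic factors at $s=4$, and they are turned into decay by a percolation argument for short-range ferromagnets. We use a different form of the identity, in which the reduced conductances can be inserted, and we replace the percolation argument by a recursion for the magnetization. No result of \cite{OpenAI,DHY,Li} is used. Apart from the Dirichlet principle, the only outside input to Theorem \ref{theo:main} is the recurrence of the network with conductances $\|x-y\|^{-4}$.

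In Section \ref{sec:mag} we reduce Theorem \ref{theo:main} to Lemma \ref{lem:key}, which is proved in Section \ref{sec:rot}. Corollary \ref{coro:sharp} and Theorem \ref{theo:below} are proved in Section \ref{sec:ferro}.

\section{The magnetization of a box}\label{sec:mag}

Throughout Sections \ref{sec:mag} and \ref{sec:rot} we fix $N\ge3$, $s\ge4$ and $\beta$. Constants $C$ depend only on these three numbers and may change from line to line. All suprema over $J$ are over couplings satisfying \eqref{eq:J}. This class is invariant under translations and under setting some couplings to $0$. Note that $|J_{xy}|\le\beta\|x-y\|^{-4}$.

We use the generators of the rotations of the first three coordinates. In the coordinates $(\sigma_1,\dots,\sigma_N)$ of a spin they are
\[
D^1=\sigma_3\partial_2-\sigma_2\partial_3,\qquad D^2=\sigma_1\partial_3-\sigma_3\partial_1,\qquad D^3=\sigma_2\partial_1-\sigma_1\partial_2 .
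\]
We write $D^a_x$ for $D^a$ acting on $S_x$, and $D^a_p=\sum_xp(x)D^a_x$ for a function $p$ supported in $\Lambda$. These operators are skew-symmetric for the uniform measure. For each cyclic permutation $(a,b,c)$ of $(1,2,3)$ and each smooth function $\varphi$ of the spins,
\begin{equation}\label{eq:ibp}
[D^a_p,D^b_q]=D^c_{pq},\qquad\la D^a_p\varphi\ra=-\la\varphi\,D^a_pW\ra .
\end{equation}

\begin{definition}
For $r\ge0$ and $1\le L\le R$ let
\begin{align*}
\theta(r)&=\sup_{J,\tau}\big|\la S_0\ra_{B_r}^{J,\tau}\big|,\\
K(r)&=\sup_{J,\tau}\sum_{u\in B_r}\max_{i,j}\big|\la S_0^iS_u^j\ra_{B_r}^{J,\tau}-\la S_0^i\ra_{B_r}^{J,\tau}\la S_u^j\ra_{B_r}^{J,\tau}\big|,\\
\eta(L,R)&=\sup_{J,\tau,\varphi}\Big|\Big\la\sum_{x\in B_L}D^3_x\varphi\Big\ra_{B_R}^{J,\tau}\Big|,
\end{align*}
where $\varphi$ ranges over the smooth functions of $(S_x)_{x\in B_L}$ with $|\varphi|\le1$.
\end{definition}

By conditioning on the spins outside a box, we see that $\theta$ is non-increasing. For the same reason, if $B_r(u)\subset\Lambda$, and if $\varphi$ is linear in $S_u$ and does not depend on the other spins of $B_r(u)$, then
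\begin{equation}\label{eq:iso}
|\la\varphi\ra_\Lambda^{J,\tau}|\le\theta(r)\sup|\varphi| .
\end{equation}
The number $\eta(L,R)$ measures how far the law of the spins in $B_L$ is from being rotation invariant. It controls $\theta$ as follows.

\begin{lemma}\label{lem:rec}
For $1\le L\le R$ and $0\le r\le L/2$ one has
\[
\theta(R)\le\tfrac\pi2\,\eta(L,R)\,\theta(r)+CL^{2-s}K(r).
\]
\end{lemma}

\begin{proof}
Since we may rotate $\tau$, it suffices to bound $\la S_0^1\ra$, where $\la\cdot\ra=\la\cdot\ra_{B_R}^{J,\tau}$. Let $m_t$ be the expectation of $S_0^1$ in $B_r$ with boundary condition $S_y$ for $y\in B_L\setminus B_r$ and $tS_y$ for $y\notin B_L$. Then $\la S_0^1\ra=\la m_1\ra$. The derivative of $m_t$ in $t\in[0,1]$ is the covariance of $S_0^1$ with $\sum_{u\in B_r}\sum_{y\notin B_L}J_{uy}S_u\cdot S_y$. As $\sum_{y\notin B_L}|J_{uy}|\le CL^{2-s}$ for $u\in B_r$, we get $|m_1-m_0|\le CL^{2-s}K(r)$.

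The function $m_0$ depends only on the spins in $B_L$ and is bounded by $\theta(r)$. Let $\rho_\alpha$ be the flow of $\sum_{x\in B_L}D_x^3$, which rotates the first two coordinates by the angle $\alpha$. Then $m_0\circ\rho_\pi=-m_0$, and $|\frac{d}{d\alpha}\la m_0\circ\rho_\alpha\ra|\le\eta(L,R)\theta(r)$. Hence $2|\la m_0\ra|\le\pi\eta(L,R)\theta(r)$.
\end{proof}

The main work lies in the next lemma. It is the only place where $N\ge3$ matters.

\begin{lemma}\label{lem:key}
One has $\eta(L,8L)\to0$ as $L\to\infty$.
\end{lemma}

\subsection{The proof of Theorem \ref{theo:main} given Lemma \ref{lem:key}}

We need a way of multiplying the magnetizations of two distant boxes. For $k\ge0$ define
\[
T_k(r)=\sup_{J,\tau}\frac1{|B_r|^k}\sum_{u_1,\dots,u_k\in B_r}\ \max_{i_0,\dots,i_k}\big|\la S_0^{i_0}S_{u_1}^{i_1}\cdots S_{u_k}^{i_k}\ra_{B_r}^{J,\tau}\big| .
\]
In particular $T_0(r)\le\theta(r)$.

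\begin{lemma}\label{lem:two}
Let $x\ne y$, $\ell=\|x-y\|\ge2(r+r')$ and $\Lambda\supset B_r(x)\cup B_{r'}(y)$. Then for all $J,\tau,i,j$
\[
|\la S_x^iS_y^j\ra_\Lambda^{J,\tau}|\le C\sum_{k\ge0}\frac{(C\ell^{4-s})^k}{k!}\,T_k(r)T_k(r').
\]
\end{lemma}

\begin{proof}
By conditioning we may assume that $\Lambda=B_r(x)\cup B_{r'}(y)$. The two boxes have at most $4\ell^2$ points each, and their distance is at least $\ell/2$. So $\Delta=\sum_{u\in B_r(x),v\in B_{r'}(y)}J_{uv}S_u\cdot S_v$ satisfies $|\Delta|\le C\ell^{4-s}\le C$. Let $\la\cdot\ra'$ be the measure in which the couplings between the boxes are set to $0$. Then
\[
|\la S_x^iS_y^j\ra_\Lambda^{J,\tau}|=\frac{|\la S_x^iS_y^je^\Delta\ra'|}{\la e^\Delta\ra'}\le C\sum_{k\ge0}\frac{|\la S_x^iS_y^j\Delta^k\ra'|}{k!}.
\]
Expand $\Delta^k$ in coordinates. The boxes are independent under $\la\cdot\ra'$, so every term factorizes, and
$|\la S_x^iS_y^j\Delta^k\ra'|\le\big(N\beta(\ell/2)^{-s}|B_r||B_{r'}|\big)^kT_k(r)T_k(r')$.
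\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main} given Lemma \ref{lem:key}]
We first show that
\begin{equation}\label{eq:32}
\theta(R)\le C(1+R)^{-3/2}.
\end{equation}
By \eqref{eq:iso} we have $K(r)\le1+2\sum_{u\in B_r\setminus\{0\}}\theta(\|u\|/2)$. Let $M\ge2$ and $R\ge8M$, and put $L=R/8$ and $r=L/M$. Suppose that $\theta(t)\le A(1+t)^{-3/2}$ for all $t\le R/16$, where $A\ge1$. Then $K(r)\le CAr^{1/2}$, and Lemma \ref{lem:rec} gives
\[
\theta(R)\le AR^{-3/2}\cdot C\big(M^{3/2}\eta(L,8L)+M^{-1/2}\big).
\]
Choose $M$ large, and then use Lemma \ref{lem:key} to choose $R_0\ge8M$ such that the last factor is at most $1/3$ for $R\ge R_0$. Then $\theta(R)\le A(1+R)^{-3/2}$. Take $A$ so large that this bound holds on $[0,R_0]$. By induction it holds on $[0,16^nR_0]$ for all $n$, which proves \eqref{eq:32}.

By \eqref{eq:iso} and \eqref{eq:32}, the expectation in the definition of $T_k(r)$ is at most
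\[
C(1+r)^{-3/2}+C\sum_{l=1}^k(1+\|u_l\|)^{-3/2}.
\]
Averaging over the $u_l$ gives $T_k(r)\le C(k+1)(1+r)^{-3/2}$. So in the situation of Lemma \ref{lem:two},
\begin{equation}\label{eq:prod}
|\la S_x^iS_y^j\ra_\Lambda^{J,\tau}|\le C(1+r)^{-3/2}(1+r')^{-3/2}.
\end{equation}

Next we bound $K(r)$ for $r\ge1$. For $u\in B_r$ with $\|u\|=m\ge1$, apply \eqref{eq:prod} to the box of radius $m/4$ around $0$ and the box of radius $\min(m/4,r-m)$ around $u$. By \eqref{eq:32}, the product of the means of $S_0^i$ and $S_u^j$ satisfies the same bound. Thus
\[
K(r)\le1+C\sum_{1\le m\le r}m\cdot m^{-3/2}\big(m^{-3/2}+(1+r-m)^{-3/2}\big)\le C .
\]
Lemma \ref{lem:rec} now gives $\theta(R)\le\frac\pi2\eta(R/8,R)\theta(R/16)+CR^{2-s}$ for $R\ge16$. For large $R$ the coefficient of $\theta(R/16)$ is at most $\frac12\,16^{2-s}$. Hence $R^{s-2}\theta(R)$ is bounded, which is (a).

For (b) we improve the bound on $T_k(r)$ for $k\ge1$. Put $u_0=0$ and let $d$ be the smallest distance between two of the points $u_0,\dots,u_k$. If none of $u_1,\dots,u_k$ lies in $B_{r/2}$, then the expectation in the definition of $T_k(r)$ is at most $\theta(r/2)\le C(1+r)^{-2}$. Otherwise $u_l\in B_{r/2}$ for some $l\ge1$, and $d\le r/2$. If $d\ge1$, the boxes $B_{d/4}$ and $B_{d/4}(u_l)$ lie in $B_r$ and contain none of the other points. Conditioning on the spins outside them and using \eqref{eq:prod}, we get the bound $C(1+d)^{-3}$, which is trivially true also for $d=0$. In all cases the expectation is at most
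\[
C(1+r)^{-2}+C\sum_{0\le l<l'\le k}(1+\|u_l-u_{l'}\|)^{-3}.
\]
Averaging gives $T_k(r)\le Ck^2(1+r)^{-2}$. Lemma \ref{lem:two} with $r=r'=\ell/4$ now yields
\begin{equation}\label{eq:final}
|\la S_x\cdot S_y\ra_\Lambda^{J,\tau}|\le C\ell^{4-2s}+C\ell^{-4}\sum_{k\ge1}\frac{(C\ell^{4-s})^kk^4}{k!}\le C\ell^{-s}
\end{equation}
whenever $\Lambda\supset B_{\ell/4}(x)\cup B_{\ell/4}(y)$, for every $\tau$. This proves (b) for Gibbs measures. A finite volume with free boundary condition can be enlarged by spins whose couplings are all $0$, so it is covered as well.
\end{proof}

\begin{remark}\rm
Part (b) also holds on the torus $(\Z/n\Z)^2$, if the distances in \eqref{eq:J} and in (b) are those of the torus. Choose representatives of $x,y$ that realize their distance $\ell\le n/2$, and a fundamental domain centered at their midpoint. For $u\in B_{\ell/4}(x)\cup B_{\ell/4}(y)$ and $v$ in this domain, the torus distance is at least $\|u-v\|/7$. So \eqref{eq:final} applies with $7^s\beta$ in place of $\beta$.
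\end{remark}

\section{Slowly varying rotations}\label{sec:rot}

In this section we prove Lemma \ref{lem:key}. We give each pair of distinct points an arbitrary orientation $e=(u,v)$ and call it an edge. We write $\|e\|=\|u-v\|$, $J_e=J_{uv}$, $W_e=J_eS_u\cdot S_v$ and $dp(e)=p(u)-p(v)$. We regard $W_e$ as a bilinear function on $\R^N\times\R^N$, also when an endpoint lies outside $\Lambda$. Every product of operators $D^a_u$ applied to $W_e$ is again bilinear, and is bounded by $|J_e|$ when $|S_u|,|S_v|\le1$. Rotation invariance says that $D^a_vW_e=-D^a_uW_e$. Therefore
\begin{equation}\label{eq:DW}
D^b_qW=\sum_edq(e)\,D^b_uW_e,\qquad
D^a_pD^b_qW=\sum_edq(e)\big(p(u)D^a_uD^b_u-p(v)D^b_uD^a_u\big)W_e .
\end{equation}

Let us explain the plan before giving the details. If $h$ is supported in $B_R$ and equals $1$ on $B_L$, then \eqref{eq:ibp}, \eqref{eq:DW} and the Cauchy--Schwarz inequality give the classical bound \cite{Mermin}
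\begin{equation}\label{eq:abelian}
\eta(L,R)^2\le\sup_{J,\tau}\big\la(D^3_hW)^2\big\ra_{B_R}^{J,\tau}=\sup_{J,\tau}\ \sum_edh(e)^2\,\big\la-(D^3_u)^2W_e\big\ra_{B_R}^{J,\tau}.
\end{equation}
For $R=8L$ and $s=4$, bounding each expectation by $|J_e|$ gives only $C\log L$. In Section \ref{sec:first} we show that the expectations decay enough to remove the logarithm. To get from a bounded quantity to a small one, we add to $D^3_hW$ a random variable that is orthogonal to all functions of the spins in $B_L$. It is built from rotations about the two other axes in all boxes of a radius $r$, and it cancels the contribution of the edges that are much shorter than $r$. The price is an error term, which is bounded uniformly in $r$ by the results of Section \ref{sec:second}. Errors from very different radii are almost orthogonal, so an average over $n$ radii has an error of order $1/n$.

\subsection{A first bound on the magnetization}\label{sec:first}

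Let $\cD(h)=\sum_x\sum_{i=1,2}(h(x+e_i)-h(x))^2$ be the nearest-neighbor energy of $h$, where $e_1,e_2$ are the unit vectors. We compare the reduced conductances with $\cD$ by the standard device of replacing a long edge by a lattice path, as in \cite{Berger,Baumler}.

\begin{lemma}\label{lem:paths}
Let $1\le r\le R$ and let $h$ be supported in $B_{R/2}$. For each edge $e=(u,v)$ let $w_e$ be a bilinear function of $S_u$ and $S_v$ with $|w_e|\le2|J_e|$. Then for all $\tau$
\[
\sum_e\min\Big(1,\frac{\|e\|}r\Big)^2dh(e)^2\,\big|\la w_e\ra_{B_R}^{J,\tau}\big|\le C\,\cD(h)\sum_{k\ge0:\,2^k\le R}\min\Big(1,\frac{2^k}r\Big)^2\theta(2^{k-1}).
\]
\end{lemma}

\begin{proof}
An edge with $dh(e)\ne0$ has an endpoint in $B_{R/2}$. The box of radius $t=\min(\|e\|,R)/2$ around this endpoint lies in $B_R$ and does not contain the other endpoint. So $|\la w_e\ra|\le2\beta\|e\|^{-4}\theta(t)$ by \eqref{eq:iso}. Writing $z\in\Z^2$ as a sum of at most $2\|z\|$ unit steps gives
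\[
\sum_x(h(x+z)-h(x))^2\le4\|z\|^2\cD(h).
\]
For $\|z\|>R$ the left side equals $2\sum_xh(x)^2$ and does not depend on $z$, so it is at most $CR^2\cD(h)$. It remains to sum over $z$. The vectors with $2^k\le\|z\|<2^{k+1}$ and $\|z\|\le R$ give the $k$-th term. The vectors with $\|z\|>R$ contribute at most $C\cD(h)\theta(R/2)$, which is bounded by a constant times the last term.
\end{proof}

\begin{lemma}\label{lem:log}
For all $k\ge0$ one has $\theta(2^k)\le C(1+k)^{-3}$.
\end{lemma}

\begin{proof}
The network on $\Z^2$ with conductances $\|x-y\|^{-4}$ is recurrent. This follows from the Fourier criterion \cite[Section 8]{Spitzer}; see \cite[Theorem 1.2 and Lemma 2.1]{Baumler} for a proof with electric networks. By the Dirichlet principle \cite[Chapter 2]{LP}, for each $L$ there are thus finitely supported functions $h$ that equal $1$ on $B_L$ and for which $\sum_e\|e\|^{-4}dh(e)^2$ is arbitrarily small. By \eqref{eq:abelian}, $\eta(L,R)\to0$ as $R\to\infty$. Lemma \ref{lem:rec} with $r=0$ gives $\lim_{R\to\infty}\theta(R)\le CL^{-2}$ for all $L$. Hence $\theta(R)\to0$.

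Now let $k\ge12$, and put $R=2^k$, $L=2^{\lfloor2k/3\rfloor}$ and $r=2^{\lfloor k/3\rfloor}$. Let $h$ be $1$ on $B_L$, $0$ outside $B_{R/2}$, and linear in $\log\|x\|$ in between. Then $\cD(h)\le C/k$. By \eqref{eq:abelian} and Lemma \ref{lem:paths}, applied with parameter $1$ in place of $r$,
\[
\eta(L,R)^2\le\frac Ck\sum_{j=0}^k\theta(2^{j-1}),
\]
and this tends to $0$ as $k\to\infty$. Since $K(r)\le Cr^2$, Lemma \ref{lem:rec} gives
\[
\theta(2^k)\le o(1)\,\theta(2^{\lfloor k/3\rfloor})+C4^{-k/3}.
\]
As $1+k\le3(1+\lfloor k/3\rfloor)$, the numbers $t_k=(1+k)^3\theta(2^k)$ satisfy $t_k\le\frac12t_{\lfloor k/3\rfloor}+C$ for large $k$. So they are bounded.
\end{proof}

\subsection{Second derivatives of the energy}\label{sec:second}

For $r\ge1$, a \emph{bump of radius $r$ at $z$} is a function $p:\Z^2\to[-1,1]$ that is supported in $B_r(z)$ and satisfies $|p(x)-p(y)|\le\|x-y\|/r$ for all $x,y$. We write $\|\varphi\|_2=\la\varphi^2\ra^{1/2}$, where $\la\cdot\ra=\la\cdot\ra_\Lambda^{J,\tau}$.

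\begin{lemma}\label{lem:hess}
Let $p$ and $q$ be bumps of radius $r$ at $z$ and $z'$, and let $\Lambda\supset B_{3r}(z)\cup B_{3r}(z')$. Then for all $J,\tau$ and all $a,b\in\{1,2,3\}$ one has $\|D^a_pD^b_qW\|_2\le C$.
\end{lemma}

\begin{proof}
We start with the case $a=b$ and $p=q$. By \eqref{eq:DW}, $(D^a_p)^2W=\sum_edp(e)^2w_e$ with $w_e=(D^a_u)^2W_e$. The edges with $\|e\|>r$ contribute at most $C|B_r|r^{-2}\le C$ in absolute value. For $2^k\le r$ let $E_k$ be the set of edges that meet $B_r(z)$ and satisfy $2^k\le\|e\|<2^{k+1}$ and $\|e\|\le r$. Put $H_k=\sum_{e\in E_k}dp(e)^2w_e$, and give $e\in E_k$ the weight $|J_e|dp(e)^2\le C4^{-k}r^{-2}$. The edges of $E_k$ at any one vertex have total weight at most $Cr^{-2}$, and all of $E_k$ has weight at most $C$.

Let $t=2^{k/2-1}$ and fix $e=(u,v)\in E_k$. The box $B_t(u)$ lies in $\Lambda$ and does not contain $v$. The edges $e'\in E_k$ that meet this box have total weight at most $C2^kr^{-2}\le C2^{-k}$. For all other $e'$, \eqref{eq:iso} gives $|\la w_ew_{e'}\ra|\le|J_eJ_{e'}|\theta(t)$. Hence
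\[
\la H_k^2\ra\le C\big(2^{-k}+\theta(2^{k/2-1})\big)\le C(1+k)^{-3}
\]
by Lemma \ref{lem:log}. The square roots of these bounds are summable, and so
\begin{equation}\label{eq:pure}
\|(D^a_p)^2W\|_2\le C .
\end{equation}

For the general case put $X=D^a_p$, $Y=D^b_q$ and $Z=[X,Y]$. Let $\Phi$ be the square root of the density of $\la\cdot\ra$, and let $(\cdot,\cdot)$ and $\|\cdot\|_0$ be the scalar product and the norm for the uniform measure. Then $\|\varphi\Phi\|_0=\|\varphi\|_2$, and
\begin{equation}\label{eq:Phi}
X\Phi=\tfrac12(XW)\Phi,\qquad XY\Phi=\big(\tfrac12XYW+\tfrac14(XW)(YW)\big)\Phi .
\end{equation}
By \eqref{eq:ibp} we have $\la(XW)^4\ra=-3\la(XW)^2X^2W\ra$. Together with \eqref{eq:pure} this gives $\|(XW)^2\|_2\le3\|X^2W\|_2\le C$. Thus $\|X\Phi\|_0$ and $\|X^2\Phi\|_0$ are at most $C$, and the same holds for every bump at $z$ or $z'$ and every axis.

If $a=b$, then $Z=0$. Otherwise $Z=\pm D^c_{pq}$ and $[Z,Y]=\pm D^a_{pq^2}$, where $c$ is the third axis. Since $pq/3$ and $pq^2/3$ are bumps at $z$, in both cases $\|Z\Phi\|_0$ and $\|[Z,Y]\Phi\|_0$ are at most $C$. Now use the operator identity
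\begin{equation}\label{eq:comm}
X^2Y^2-2YX^2Y+Y^2X^2=[[X^2,Y],Y]=2Z^2+X[Z,Y]+[Z,Y]X .
\end{equation}
Applying it to $\Phi$, taking the scalar product with $\Phi$ and using skew-symmetry, we obtain
\[
\|XY\Phi\|_0^2=(X^2\Phi,Y^2\Phi)+\|Z\Phi\|_0^2+(X\Phi,[Z,Y]\Phi)\le C .
\]
As $\|(XW)(YW)\|_2\le C$ by the Cauchy--Schwarz inequality, \eqref{eq:Phi} gives $\|XYW\|_2\le C$.
\end{proof}

\subsection{The proof of Lemma \ref{lem:key}}

Let $h$ be supported in $\Lambda$, and let $F$ and $G$ be antisymmetric real functions supported in $\Lambda\times\Lambda$. For an edge $e=(u,v)$ we write $F(e)=F(u,v)$ and $\omega_e=-\sum_{a=1}^3(D^a_u)^2W_e$. Since $\omega_e=2J_e\sum_{i\le3}S_u^iS_v^i$, we have $|\omega_e|\le2|J_e|$. For each cyclic permutation $(a,b,c)$ of $(1,2,3)$ define
\[
U^c=D^c_hW,\qquad P^c_F=\sum_{x,y}F(x,y)D^a_xD^b_y,\qquad V^c_F=e^{-W}P^c_Fe^W .
\]
As $F$ vanishes on the diagonal, $P_F^c$ is symmetric for the uniform measure. Therefore
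\begin{equation}\label{eq:V}
\la V^c_F\,\varphi\ra=\la P^c_F\varphi\ra
\end{equation}
for all smooth $\varphi$. Finally, let
\begin{align*}
Q^c(F,G)&=\sum_{x,y,z,w}F(x,y)G(z,w)\Big[(D^a_xD^a_zW)(D^b_yD^b_wW)+(D^b_yD^a_zW)(D^a_xD^b_wW)\Big]
\end{align*}
and $Q=Q^1+Q^2+Q^3$.

\begin{lemma}\label{lem:identity}
The bilinear form $\la Q(F,G)\ra$ is symmetric, and
\[
\sum_{c=1}^3\big\la(U^c+V^c_F)^2\big\ra=\sum_e\big(dh(e)-F(e)\big)^2\la\omega_e\ra+\la Q(F,F)\ra .
\]
\end{lemma}

\begin{proof}
Both claims follow from the three identities
\begin{align}
\textstyle\sum_c\la(U^c)^2\ra&=\textstyle\sum_edh(e)^2\la\omega_e\ra,\label{eq:UU}\\
\textstyle\sum_c\la U^cV^c_F\ra&=-\textstyle\sum_edh(e)F(e)\la\omega_e\ra,\label{eq:UV}\\
\textstyle\sum_c\la V^c_FV^c_G\ra&=\textstyle\sum_eF(e)G(e)\la\omega_e\ra+\la Q(F,G)\ra.\label{eq:VV}
\end{align}
The first one is immediate from \eqref{eq:ibp} and \eqref{eq:DW}. For the other two, fix $(a,b,c)$ and an edge $e=(u,v)$. Write $X,Y,Z$ for $D^a_u,D^b_u,D^c_u$, so that $[X,Y]=Z$, $[Y,Z]=X$ and $[Z,X]=Y$. Write $X',Y'$ for $D^a_v,D^b_v$. On functions of $S_u$ and $S_v$ the operator $P^c_F$ acts as $F(e)\Pi$, where $\Pi=XY'-X'Y$.

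Primed operators commute with unprimed ones, and $X_1'\cdots X_k'W_e=(-1)^kX_k\cdots X_1W_e$ for any generators $X_1,\dots,X_k$. The commutation relations give $XZ=ZX-Y$ and $YZ=ZY+X$, and hence $XZY-YZX=Z^2-X^2-Y^2$. With these rules and \eqref{eq:comm} we find
\begin{align*}
\Pi ZW_e&=(YZX-XZY)W_e=(X^2+Y^2-Z^2)W_e,\\
\Pi^2W_e&=(X^2Y^2-XYXY-YXYX+Y^2X^2)W_e\\
&=(XZY-YZX)W_e=(Z^2-X^2-Y^2)W_e,\\
(Y'\Pi X-Y\Pi X')W_e&=(X^2Y^2-2YX^2Y+Y^2X^2)W_e=2(Z^2-X^2)W_e,\\
(X\Pi Y'-X'\Pi Y)W_e&=(X^2Y^2-2XY^2X+Y^2X^2)W_e=2(Z^2-Y^2)W_e .
\end{align*}
By \eqref{eq:V} and \eqref{eq:DW}, $\la U^cV^c_F\ra=\sum_edh(e)F(e)\la\Pi ZW_e\ra$. The sum of $(X^2+Y^2-Z^2)W_e$ over the three cyclic permutations is $-\omega_e$, which proves \eqref{eq:UV}.

For \eqref{eq:VV} note that
\[
V^c_G=P^c_GW+\sum_{z,w}G(z,w)(D^a_zW)(D^b_wW).
\]
We apply $P^c_F$ and use the product rule. The terms in which the two derivatives of $P_F^c$ fall on different factors add up to $Q^c(F,G)$. In the terms in which both fall on the same factor, we remove the other factor by the integration by parts \eqref{eq:ibp}. By \eqref{eq:V} this gives
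\[
\la V^c_FV^c_G\ra=\la Q^c(F,G)\ra+\Big\la P^c_FP^c_GW-\sum_{z,w}G(z,w)\big(D^b_wP^c_FD^a_zW+D^a_zP^c_FD^b_wW\big)\Big\ra .
\]
The expression in the last expectation is linear in $W$. The contribution of $W_e$ to it is $F(e)G(e)$ times
\[
\big(\Pi^2-(Y'\Pi X-Y\Pi X')-(X\Pi Y'-X'\Pi Y)\big)W_e=(X^2+Y^2-3Z^2)W_e .
\]
The sum of the right side over the three cyclic permutations is $\omega_e$. This proves \eqref{eq:VV}.
\end{proof}

We now choose $h$ and $F$. From here on $\Lambda=B_{8L}$ and $h(x)=\min\big(1,(3-\|x\|/L)_+\big)$. Thus $h$ is $1/L$-Lipschitz, equals $1$ on $B_{2L}$, vanishes outside $B_{3L}$, and satisfies $\cD(h)\le C$.

\begin{definition}
For $1\le r\le L/2$ let $\chi(x)=\kappa_r(1-\|x\|/r)_+$, where $\kappa_r\le C/r$ is chosen such that $\sum_x\chi(x)^2=1$. Define
\[
\psi_r(x-y)=\sum_{z\in\Z^2}\chi(x-z)\chi(y-z),\qquad F_r(x,y)=\big(h(x)-h(y)\big)\psi_r(x-y).
\]
\end{definition}

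We record two properties. First, $\psi_r\ge0$ and $1-\psi_r(y)=\frac12\sum_x(\chi(x+y)-\chi(x))^2$, so
\begin{equation}\label{eq:psi}
0\le1-\psi_r(y)\le C\min(1,\|y\|/r).
\end{equation}
Second, the functions $q_z(x)=\chi(x-z)/\kappa_r$ and $p_z(x)=\frac L{2r}(h(x)-h(z))q_z(x)$ are bumps of radius $r$ at $z$. The function $p_z$ vanishes identically unless $z$ belongs to $I_r=\{z:2L-r<\|z\|<3L+r\}$. Hence
\begin{equation}\label{eq:tensor}
F_r(x,y)=\lambda_r\sum_{z\in I_r}\big(p_z(x)q_z(y)-q_z(x)p_z(y)\big),\qquad\lambda_r=\frac{2r\kappa_r^2}L\le\frac C{rL},
\end{equation}
and $|I_r|\le CL^2$. In particular $F_r(x,y)=0$ unless both $x$ and $y$ lie in $B_{4L}\setminus B_L$.

\begin{lemma}\label{lem:Q}
For all $1\le r\le r'\le L/2$ and all $J,\tau$,
\[
|\la Q(F_r,F_r)\ra|\le C\qquad\text{and}\qquad|\la Q(F_r,F_{r'})\ra|\le Cr^3/r' .
\]
\end{lemma}

\begin{proof}
For $z\in I_r$ and $z'\in I_{r'}$ let $m(z,z')$ be the maximum of $|D^a_pD^b_qW|$. Here $a$ and $b$ range over the axes, $p$ ranges over the two bumps at $z$ in the expansion \eqref{eq:tensor} of $F_r$, and $q$ over the two bumps at $z'$ in that of $F_{r'}$. Inserting \eqref{eq:tensor} in the definition of $Q$ gives
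\begin{equation}\label{eq:Qm}
|Q(F_r,F_{r'})|\le\frac C{rr'L^2}\sum_{z\in I_r}\sum_{z'\in I_{r'}}m(z,z')^2 .
\end{equation}
Moreover, \eqref{eq:DW} shows that
\begin{equation}\label{eq:crude}
|D^a_pD^b_qW|\le\sum_{x\in B_r(z)}\sum_{y\ne x}|J_{xy}|\,|q(x)-q(y)| .
\end{equation}

Let $r=r'$. If $\|z-z'\|\le4r$, then $\la m(z,z')^2\ra\le C$ by Lemma \ref{lem:hess}, which applies because $B_{3r}(z)$ and $B_{3r}(z')$ lie in $B_{5L}$. If $\|z-z'\|>4r$, only the pairs with $y\in B_r(z')$ contribute to \eqref{eq:crude}, and so $m(z,z')\le Cr^4\|z-z'\|^{-4}$. Thus $\sum_{z'}\la m(z,z')^2\ra\le Cr^2$ for each $z$, and \eqref{eq:Qm} gives the first bound.

For general $r\le r'$ we use that $\sum_y|J_{xy}|\|x-y\|\le C$. By \eqref{eq:crude} and the Lipschitz bound on $q$, we have $m(z,z')\le Cr^2/r'$. For given $x$ and $y$ there are at most $Cr'^2$ points $z'$ whose bumps do not vanish at both $x$ and $y$. So \eqref{eq:crude} also gives $\sum_{z'}m(z,z')\le Cr^2r'$. Hence $\sum_{z'}m(z,z')^2\le Cr^4$, and \eqref{eq:Qm} gives the second bound.
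\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $n\ge2$, and define $r_1=n$ and $r_{i+1}=r_i^4$. For $L\ge2r_n$ put $F=\frac1n\sum_{i=1}^nF_{r_i}$. Let $\varphi$ be a smooth function of the spins in $B_L$ with $|\varphi|\le1$. The operator $P^3_F$ does not act on these spins, so $\la V^3_F\varphi\ra=0$ by \eqref{eq:V}. Since $h=1$ on $B_L$, we get from \eqref{eq:ibp} that
\[
\Big\la\sum_{x\in B_L}D^3_x\varphi\Big\ra^2=\big\la(U^3+V^3_F)\varphi\big\ra^2\le\sum_{c=1}^3\big\la(U^c+V^c_F)^2\big\ra .
\]
We evaluate the right side with Lemma \ref{lem:identity}. By \eqref{eq:psi} we have $|dh(e)-F(e)|\le C\min(1,\|e\|/n)|dh(e)|$. Lemmas \ref{lem:paths} and \ref{lem:log} thus give
\[
\sum_e\big(dh(e)-F(e)\big)^2|\la\omega_e\ra|\le C\sum_{k\ge0}\min\Big(1,\frac{2^k}n\Big)^2(1+k)^{-3}\le\frac C{(\log n)^2}.
\]
For $i<j$ one has $r_i^3/r_j\le1/n$. So by Lemma \ref{lem:Q} and the symmetry of $\la Q\ra$,
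\[
\la Q(F,F)\ra=\frac1{n^2}\sum_i\la Q(F_{r_i},F_{r_i})\ra+\frac2{n^2}\sum_{i<j}\la Q(F_{r_i},F_{r_j})\ra\le\frac Cn .
\]
These bounds are uniform in $J$, $\tau$ and $\varphi$. Hence $\eta(L,8L)\le C/\log n$ for all $L\ge2r_n$. As $n$ was arbitrary, the lemma follows, and the proof of Theorem \ref{theo:main} is complete.
\end{proof}

\section{Ferromagnetic couplings}\label{sec:ferro}

In this section $J\ge0$, the boundary condition is free, and we write $g(x,y)=\la S_x\cdot S_y\ra_\Lambda^{J,0}$. By rotation invariance $g(x,y)=N\la S^1_xS^1_y\ra_\Lambda^{J,0}$.

\begin{proof}[Proof of Corollary \ref{coro:sharp}]
The upper bound is Theorem \ref{theo:main}(b). For the lower bound, condition on the absolute values of all first coordinates and on all other coordinates. The signs of the first coordinates then form an Ising ferromagnet with couplings $J_{uv}|S_u^1||S_v^1|$. By the Griffiths inequalities \cite{Ginibre}, its two-point function decreases if we delete all edges except $\{x,y\}$. Thus
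\[
g(x,y)\ge N\big\la|S_x^1||S_y^1|\tanh\big(J_{xy}|S_x^1||S_y^1|\big)\big\ra_\Lambda^{J,0}.
\]
Since $\sum_v|J_{uv}|$ is bounded, the joint density of $S_x$ and $S_y$ is bounded from below by a positive constant. So the right side is at least $cJ_{xy}$.
\end{proof}

The last argument also shows that $g\ge0$ for all $J\ge0$. For Theorem \ref{theo:below} we use the following inequality of Aizenman and Simon \cite[Section 4]{AS}. For $N=3$, all $J\ge0$, all $B\subset\Lambda$, $x\in B$ and $y\in\Lambda\setminus B$,
\begin{equation}\label{eq:AS}
g(x,y)\le\sum_{u\in B}\sum_{v\in\Lambda\setminus B}g(x,u)\,J_{uv}\,g(v,y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo:below}]
We start with $N=3$. For $\delta\in[0,1)$ let $\theta_\delta$ be defined like $\theta$, with $s=4-\delta$. Truncating $|J_{uv}|$ at $\beta\|u-v\|^{-4}$ changes the function $W$ of a fixed box by an amount that tends to $0$ uniformly as $\delta\to0$. Hence $\theta_\delta(t)\to\theta_0(t)$ for each $t$. For an integer $r\ge1$ put
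\[
\phi(\delta,r)=\sum_{u\in B_r}a_\delta(u)\sum_{v\notin B_r}\beta\|u-v\|^{-4+\delta},
\]
where $a_\delta(0)=1$ and $a_\delta(u)=\theta_\delta(\|u\|/2)$ for $u\ne0$. By Theorem \ref{theo:main}(a) with $s=4$,
\[
\phi(0,r)\le C\sum_{m=0}^r(1+m)^{-1}(1+r-m)^{-2}\le\frac Cr .
\]
So we can fix first $r$ and then $\delta>0$ such that $\phi(\delta,r)\le1/2$.

After adding uncoupled spins to $\Lambda$ if necessary, \eqref{eq:iso} gives $g(x,u)\le a_\delta(u-x)$. Let $\Gamma=\max_{x\in\Lambda}\sum_{y\in\Lambda}g(x,y)$, which is finite. Summing \eqref{eq:AS} with $B=B_r(x)\cap\Lambda$ over $y$ gives $\Gamma\le|B_r|+\Gamma/2$. Hence $\Gamma\le2|B_r|$.

For $N>3$ we condition on all coordinates after the third, as in \cite{OpenAI}. Write the first three coordinates of $S_u$ as $\varrho_u\hat S_u$ with $\varrho_u\in[0,1]$ and $|\hat S_u|=1$. Conditionally, $\hat S$ is an $O(3)$ model with couplings $0\le J_{uv}\varrho_u\varrho_v\le J_{uv}$. Since $g(x,y)=\frac N3\la\varrho_x\varrho_y\,\hat S_x\cdot\hat S_y\ra_\Lambda^{J,0}$, the case $N=3$ gives $\sum_yg(x,y)\le\frac{2N}3|B_r|$.
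\end{proof}

\end{document}
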